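\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\bz}{\bar\zeta}
\newcommand{\dwedge}{\mathbin{\dot\wedge}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\renewcommand{\thesubsection}{\thetheorem}

\title[Rigidity of embedded minimal surfaces]{Flux, torque, and the rigidity\\ of embedded minimal surfaces}
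\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{section:intro}

This paper shows that a helicoid with any number of handles cannot be deformed, with its asymptotic helicoid held fixed, unless both its fluxes and its torques change. No symmetry is assumed. The result comes from a single inequality that holds on every complete, embedded minimal surface of finite topology in $\RR^3$: the change in flux and the change in torque always link positively.

We begin with some definitions. Throughout, $M$ is a complete, connected, embedded, nonflat minimal surface in $\RR^3$ of finite genus $g$ and with finitely many ends. Such a surface is properly embedded~\cite{CM08}. If it has one end, then it is asymptotic to a helicoid \cite{BB11a,MP19} and is called a {\em genus-$g$ helicoid}. If it has more than one end, then it has finite total curvature~\cite{Col97}.

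Let $X$ be the position vector, let $N$ be a unit normal to $M$, and let $dX^*=dX\times N$. The {\em flux} and the {\em torque} of a closed curve $\gamma$ in $M$ are
\[
  F(\gamma)=\int_\gamma dX^*, \qquad T(\gamma)=\int_\gamma X\times dX^*.
\]
Both integrands are closed, so $F$ and $T$ are classes in $H^1(M;\RR^3)$.

A {\em Jacobi field} is a solution $u$ of $\Delta u-2Ku=0$ on $M$. We call it {\em decaying} if it tends to $0$ at infinity. We write $\delta F$ and $\delta T$ for the first variations of flux and torque under the deformation with velocity $uN$. If $u$ is decaying, then $\delta F$ has a natural lift to the compactly supported cohomology $H^1_c(M;\RR^3)$. (If $M$ has one end, then $H^1_c=H^1$. If it has several, the lift also records the variation of flux across arcs running from one end to another.)

The surface divides $\RR^3$ into two closed regions $W^+$ and $W^-$, labeled so that $N$ points out of $W^+$. Since $H^1_c(\RR^3)=H^2_c(\RR^3)=0$, the Mayer--Vietoris sequence shows that each $\alpha\in H^1_c(M)$ is uniquely a sum $\alpha_++\alpha_-$, where $\alpha_\pm$ is the restriction of a class in $H^1_c(W^\pm)$. The {\em linking form} of $M$ is
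\[
  \ell(\alpha,\beta)=\int_M(\alpha_+-\alpha_-)\wedge\beta,
  \qquad \alpha\in H^1_c(M),\quad \beta\in H^1(M).
\]
For $\RR^3$-valued classes we sum over the three components.

\begin{theorem}\label{thm:first}
If $u$ is a nonzero decaying Jacobi field on $M$, then
\[
  \ell(\delta F,\delta T)>0 .
\]
\end{theorem}

For a genus-$g$ helicoid the inequality has a concrete form. Choose a basis of $H_1(M;\RR)$ consisting of cycles $\gamma_1,\dots,\gamma_g$ that bound in $W^-$ and cycles $\gamma_1',\dots,\gamma_g'$ that bound in $W^+$, with intersection numbers $\gamma_j\cdot\gamma_k'=\delta_{jk}$. Then the theorem says that
\[
  \sum_{j=1}^g\Big(\delta F(\gamma_j)\cdot\delta T(\gamma_j')
  +\delta F(\gamma_j')\cdot\delta T(\gamma_j)\Big)>0 .
\]

Theorem~\ref{thm:first} implies that the degeneracy of $M$ is controlled by the genus alone:

\begin{theorem}\label{thm:second}
\leavevmode
\begin{enumerate}
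\item Suppose $M$ is a genus-$g$ helicoid. Every bounded Jacobi field is the sum of a field $v\cdot N$, with $v\in\RR^3$, and a decaying one. A decaying Jacobi field is determined by $\delta F$, and it is also determined by $\delta T$. The decaying Jacobi fields form a space of dimension at most $3g$.
\item Suppose $M$ has more than one end. A decaying Jacobi field is determined by $\delta T$. A square-integrable Jacobi field is determined by the values of $\delta F$ on closed curves. The square-integrable Jacobi fields form a space of dimension at most $3g$, whatever the number of ends.
\end{enumerate}
\end{theorem}

There is also a nonlinear version. Every genus-$g$ helicoid is similar to one that is {\em normalized}, that is, asymptotic to a fixed helicoid $H$ in the manner described in Section~\ref{s:ends}. Let $\Mm_g$ be the space of marked, normalized genus-$g$ helicoids, topologized by their Weierstrass data (see Section~\ref{section:local}). The markings identify the cohomology groups of these surfaces.

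\begin{theorem}\label{thm:third}
Let $g\ge1$, let $M\in\Mm_g$, and let $\ell$ be the linking form of $M$. Then $M$ has a neighborhood in $\Mm_g$ such that any two distinct surfaces in it, with fluxes $F,F'$ and torques $T,T'$, satisfy
\[
  \ell(F-F',\,T-T')>0 .
\]
In particular, a genus-$g$ helicoid is locally determined by its flux, and it is locally determined by its torque.
\end{theorem}

The first genus-one helicoid was found by Hoffman, Karcher, and Wei~\cite{HKW93}. Embedded examples were constructed by Weber, Hoffman, and Wolf~\cite{WHW09} and, variationally, by Hoffman and White~\cite{HW08}. Hoffman, Traizet, and White~\cite{HTW16} extended the variational method to every genus.

Uniqueness, which was left open in~\cite{HW08}, has proved to be harder. Meeks and Rosenberg~\cite{MR05} established it in genus zero. In genus one, Bernstein and Breiner~\cite{BB11b} showed that every example has a rotational symmetry, and Ji, Liu, Xie, and Yang~\cite{JLXY26} recently showed that only one example contains two orthogonal lines. Both arguments depend on special features of curves of low genus. In general genus even local uniqueness is an open problem; see the account in \cite[\S1]{JLXY26} of P\'erez's 2026 ICM lecture. For surfaces of finite total curvature, P\'erez and Ros~\cite{PR96} showed that the decaying Jacobi fields govern the local structure of the moduli space. These fields have been computed for particular examples, notably the Costa--Hoffman--Meeks surfaces \cite{Nay93,Mor09}.

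Our theorems do not settle the uniqueness problem, or even show that genus-$g$ helicoids are isolated. The screw motions of $H$ account for one decaying Jacobi field, and Theorem~\ref{thm:second} leaves room for $3g-1$ more. What we prove is local uniqueness once either of the two classical conserved quantities is prescribed.

The closest precedent is the theorem of L\'opez and Ros~\cite{LR91}, in which embeddedness constrains the flux by way of a global deformation and the maximum principle. Here embeddedness enters through an integral identity on the two sides of the surface. That identity is a version of the spinorial Reilly formula, which goes back to Witten~\cite{Wit81}. Hijazi, Montiel, and Zhang~\cite{HMZ01} and Hijazi and Montiel~\cite{HM14} applied it to single-valued spinors on the boundary of a compact domain, and we use the boundary condition of~\cite{HM14}. The idea of applying Reilly's formula to the sides of an embedded minimal surface is due to Choi and Wang~\cite{CW83}. We also use the spinor representation of minimal surfaces~\cite{KS96}, Bobenko's observation~\cite{Bob98} that the spinors of a helicoidal end are of Baker--Akhiezer type, and the conjugation of Jacobi fields \cite{MoR91,EK93,KKR06,MPR15}. The new steps are to allow the spinors to have periods, to divide the periods between the two sides, and to recognize the resulting boundary term as torque.

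\section{Outline of the proof}\label{section:outline}

\refstepcounter{theorem}\subsection{The case of constant flux}

A minimal surface is locally the real part of a holomorphic curve $X+iX^*$ in $\CC^3$, and a Jacobi field gives an infinitesimal deformation $Z$ of that curve. The real part of $Z$ is single-valued, and the periods of its imaginary part are $\delta F$. The Weierstrass data of $M$ can be packaged as a row vector $s=(s_1,s_2)$ of holomorphic spinors. If we write $Z$ as a $2\times2$ matrix $\hat Z$, then $s\hat Z$ is a pair of holomorphic spinors from which $u$ can be recovered.

Suppose first that $\delta F=0$, and let $\varphi$ be one of those two spinors. Choose a map $\psi:W^+\to\CC^2$ with $s\psi=\varphi$ on $M$. Because $M$ is minimal and $\varphi$ is holomorphic, an integration by parts gives
\[
  \int_{W^+}|\nabla\psi|^2=\int_{W^+}|D\psi|^2,
\]
where $D$ is the Dirac operator. The boundary condition leaves enough freedom to make the right side as small as we like. Thus $\varphi=s\psi$ for a constant $\psi$, and the deformation is trivial.

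\refstepcounter{theorem}\subsection{Using both sides}

If $\delta F\ne0$, then $\varphi$ is multivalued. Its periods usually extend to neither side of $M$, so the argument breaks down. However, $\delta F=\alpha_++\alpha_-$, and $\alpha_\pm$ does extend to $W^\pm$. The single-valued case gives a vanishing theorem, and that theorem lets us split $\varphi$ into two holomorphic spinors with periods $\alpha_+$ and $\alpha_-$.

We extend each of them to its own side. The integration by parts now leaves a boundary term $\pm B(\alpha_\pm,\alpha_\pm)$, which must be nonnegative. The form $B$ turns out to be symmetric, so the sum of the two boundary terms is
\[
  B(\alpha_++\alpha_-,\ \alpha_+-\alpha_-).
\]
A direct calculation identifies this with $2\ell(\delta F,\delta T)$.

\refstepcounter{theorem}\subsection{Difficulties at infinity}

The regions $W^\pm$ are not compact, so three things have to be checked:
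\begin{enumerate}
\item The spinors must have extensions for which the integration by parts has no contribution from infinity.
\item A decaying Jacobi field must give spinors of that kind.
\item It must be possible to make $D\psi$ small.
\end{enumerate}
The first is the most delicate, because our spinors decay only logarithmically along the sheets of a helicoid. What saves us is that consecutive sheets have opposite normals. Consequently the condition $s\psi=\varphi$ essentially prescribes one component of $\psi$ on one sheet and the other component on the next, so $\psi$ can be taken constant on the vertical segments between them. We treat (1) in Section~\ref{section:spinors}, (2) in Section~\ref{section:jacobi}, and (3) in the appendix.

\section{Spinors and their extensions}\label{section:spinors}

\refstepcounter{theorem}\subsection{The spinor representation}\label{s:spinors}

For $v\in\CC^3$, let
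\[
  \hat v=\begin{pmatrix}v_3&v_1-iv_2\\ v_1+iv_2&-v_3\end{pmatrix}
        =v_1\sigma_1+v_2\sigma_2+v_3\sigma_3 .
\]
Dot and cross products are complex bilinear, and $\dagger$ denotes the conjugate transpose. We have
\begin{equation}\label{e:pauli}
  \hat v\hat w=(v\cdot w)I+i\,\widehat{v\times w},\qquad
  \tr(\hat v\,\hat v'\,\hat v'')=2i\,v\cdot(v'\times v'').
\end{equation}
For vector-valued one-forms, we write $\alpha\dwedge\beta=\sum_k\alpha_k\wedge\beta_k$.

Orient $M$ by $N$, so that $M=\partial W^+$. Let $G$ be the stereographic projection of $N$, and let $dh=dx_3+i\,dx_3^*$. There is a square root $S$ of the canonical bundle of $M$, with holomorphic sections $s_1$ and $s_2$ having no common zeros, such that
\[
  s_1^2=\tfrac12G\,dh,\qquad s_1s_2=\tfrac12\,dh,\qquad s_2^2=\tfrac12G^{-1}dh .
\]
Let $s$ be the row $(s_1,s_2)$ and let $t$ be the column $\eps s^T=(s_2,-s_1)^T$, where $\eps=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The Weierstrass representation then reads
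\begin{equation}\label{e:weierstrass}
  \partial\hat X=ts,\qquad \dbar\hat X=s^\dagger t^\dagger,\qquad
  \hat N=\frac{2s^\dagger s}{|s|^2}-I .
\end{equation}
Note that $st=0$, and that
\begin{equation}\label{e:transpose}
  \hat v\,t=-\eps\,(s\hat v)^T\qquad (v\in\CC^3).
\end{equation}
Given a local holomorphic coordinate $\zeta$, we use $\sqrt{d\zeta}$ to regard spinors as functions. Then $s\hat v=0$ if and only if $v$ is a multiple of $X_\zeta$.

\refstepcounter{theorem}\subsection{The ends}\label{s:ends}

The surface $M$ is conformally a compact Riemann surface $\Sigma$ with finitely many punctures. Let $\rho=(x_1^2+x_2^2)^{1/2}$.

Suppose first that $M$ has {\em several ends}, and thus finite total curvature. The following facts are standard~\cite{HK97}. After a rotation, the part of $M$ where $\rho$ is large is a finite union of disjoint graphs, each of height $O(\log\rho)$. Taken in order of height, the ends are alternately zeros and poles of $G$. The bundle $S$ extends to a square root of the canonical bundle of $\Sigma$. At an end where $G=\infty$, the spinor $s_1$ has a simple pole and $s_2$ is regular; at the other ends the roles are reversed. If $\zeta$ is a coordinate centered at a puncture, then $|\zeta|$ is comparable to $1/\rho$ and $|dX|$ is comparable to $\rho^2|d\zeta|$.

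Now suppose that $M$ has {\em one end}, $p$. By Bernstein and Breiner \cite[Theorem~1.1 and Corollary~1.2]{BB11a}, after a similarity of $\RR^3$ there is a function $z=x+iy$ with a simple pole at $p$ such that, near $p$,
\begin{equation}\label{e:end}
  G=e^{iz},\qquad h=z+O(z^{-1}),\qquad x_3=\re h .
\end{equation}
Here and below, $O(z^{-k})$ denotes a function that is holomorphic at $p$ and vanishes there to order at least $k$.

\begin{lemma}\label{lemma:laurent}
Let $P$ be a polynomial with $P(0)\ne0$, and let $f$ be holomorphic for large $|z|$. If $P(d/dz)f$ is bounded, then $f$ is the sum of an entire solution of $P(d/dz)f=0$ and a function that is holomorphic at $\infty$.
\end{lemma}

\begin{proof}
Split the Laurent series of $f$ as $f_++f_-$, where $f_-$ consists of the negative powers. The operator $P(d/dz)$ preserves this splitting, so $P(d/dz)f_+$ is a constant $c$. Then $f_+-c/P(0)$ solves the homogeneous equation.
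\end{proof}

The forms $G^{\pm1}dh$ are holomorphic on $M$, so they have no periods around $p$. By the lemma, with $P(d/dz)=d/dz\pm i$, they have unique primitives near $p$ of the form
\[
  \int G\,dh=Gf_1,\quad f_1=-i+O(z^{-2}),\qquad
  \int\frac{dh}{G}=\frac{f_2}{G},\quad f_2=i+O(z^{-2}).
\]
Thus after a horizontal translation we have $X=\re\Zz$ near $p$, where
\begin{equation}\label{e:normalized}
  \hat\Zz=\begin{pmatrix}h&f_2/G\\-Gf_1&-h\end{pmatrix}.
\end{equation}
We say that $M$ is {\em normalized} if \eqref{e:end} and \eqref{e:normalized} hold. In that case
\begin{equation}\label{e:horizontal}
  x_1+ix_2=\tfrac12e^{ix}\big(\bar f_2\,e^{y}-f_1\,e^{-y}\big),
\end{equation}
so $M$ is asymptotic to the helicoid $H$ given by $x_1+ix_2=-ie^{ix}\sinh y$, $x_3=x$.

From now on we assume that $M$ has been positioned as above. This is harmless. Dilations multiply $\ell(\delta F,\delta T)$ by a positive factor, and orthogonal maps and reversal of $N$ preserve it. A translation by $v$ adds $\int(\alpha_+-\alpha_-)\dwedge(v\times\alpha)$ to it, where $\alpha=\delta F$. In that integral the cross terms cancel, and the other two terms vanish by Stokes' theorem on $W^\pm$.

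\refstepcounter{theorem}\subsection{Two line bundles}

We define line bundles $S_1$ and $S_2$ on $\Sigma$, both equal to $S$ on $M$. If $M$ has several ends, we let $S_1=S_2=S$. If $M$ has one end, we let $S_j$ be the extension of $S$ for which $s_j/z$ is a holomorphic frame at $p$.

In both cases, $S_1\otimes S_2$ is the canonical bundle of $\Sigma$ and
\begin{equation}\label{e:degree}
  \deg S_1=\deg S_2=g-1 .
\end{equation}
(To see this when there is one end, note that $dh$ has $2g$ zeros. Since $dG/G$ has no residue at $p$, the function $G=s_1/s_2$ has as many zeros as poles on $M$. Thus $s_j$ is a section of $S_j$ with $g$ zeros and one pole.)

\begin{lemma}\label{lemma:extension}
Let $W$ be $W^+$ or $W^-$, and let $\varphi$ be a smooth section of $S_1$ or of $S_2$ that is holomorphic near the punctures. Then there is a smooth map $\psi:W\to\CC^2$ with $s\psi=\varphi$ on $M$, and there are smooth, compactly supported functions $\eta_R:W\to[0,1]$, equal to $1$ on any given compact set for large $R$, such that
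\begin{enumerate}
\item $\int_W|\nabla\psi|^2<\infty$,
\item $\int_W|\nabla\eta_R|\,|\psi|\,|\nabla\psi|\to0$ as $R\to\infty$, and
\item $\int_Md\eta_R\wedge\psi^\dagger(\dbar\hat X)\psi\to0$ as $R\to\infty$.
\end{enumerate}
If $M$ has several ends, we may also require that, outside a compact set, $\psi$ vanish wherever $|x_3|\ge\rho$.
\end{lemma}

\begin{proof}
The condition $s\psi=\varphi$ can be satisfied locally, since $s$ never vanishes, and it is preserved by partitions of unity. Thus we need only define $\psi$ outside a compact set. We write $\lesssim$ for an inequality up to a constant factor.

Suppose $M$ has several ends. On the successive graphs, the boundary condition is alternately
\[
  \psi_1+G^{-1}\psi_2=\varphi/s_1\qquad\text{and}\qquad G\psi_1+\psi_2=\varphi/s_2 .
\]
In each equation, the nonconstant coefficient and the right side are holomorphic and vanish at the puncture. Hence they are $\lesssim\rho^{-1}$ and their gradients are $\lesssim\rho^{-2}$. Between two consecutive graphs, let $\psi$ be constant on each vertical segment and solve the two equations at its endpoints. Above the top graph or below the bottom graph, solve the single equation by setting the component with the small coefficient equal to $0$. Extend that solution to be constant on vertical rays, and multiply by a cutoff function of $x_3/\rho$. Then $|\psi|\lesssim|X|^{-1}$ and $|\nabla\psi|\lesssim|X|^{-2}$. This gives (1). If $\eta_R$ is a fixed cutoff function of $|X|/R$, then the integrals in (2) and (3) are $\lesssim1/R$.

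Now suppose $M$ has one end. We treat $S_1$; for $S_2$, interchange the two components of $\psi$ and replace $G$ by $1/G$. Near $p$ we have $\varphi=\lambda s_1$ with $\lambda=O(z^{-1})$, so the boundary condition is
\begin{equation}\label{e:bc}
  G\psi_1+\psi_2=G\lambda .
\end{equation}

By \eqref{e:horizontal}, the quantities $1+\rho$, $\cosh y$, and $|dX|/|dz|$ are comparable near $p$. If $\rho_0$ is large, then $M\cap\{\rho\ge\rho_0\}$ has two components, one with $y>0$ and one with $y<0$. On them, $\log(x_1+ix_2)$ is $C^1$-close to $i\bar z$ and to $iz$, respectively, up to additive constants. Hence each component is an infinite-sheeted graph over $\{\rho\ge\rho_0\}$, and a vertical line meets the two alternately, at intervals close to $\pi$. Thus each point of $W\cap\{\rho\ge\rho_0\}$ lies on a vertical segment in $W$ whose endpoints are in $M$ and have coordinates $z_+$ and $z_-$ satisfying
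\[
  |\re z_\pm-x_3|\lesssim1,\qquad |\im z_\pm\mp\log\rho|\lesssim1,\qquad
  |\nabla z_\pm|\lesssim1/\rho .
\]
By patching $|z_+|$ to $(1+x_3^2)^{1/2}$ in the region $\rho_0\le\rho\le2\rho_0$, we get a smooth function $r$ on $W$ that is comparable to $1+|x_3|+\log(1+\rho)$ and satisfies $|\nabla r|\lesssim1/(1+\rho)$.

Let $G_\pm$ and $\lambda_\pm$ be the values of $G$ and $\lambda$ at $z_\pm$. For $\rho\ge\rho_0$, we solve \eqref{e:bc} at both endpoints of the segment:
\[
  \psi_1=\lambda_-+\frac{G_+}{G_--G_+}(\lambda_--\lambda_+),\qquad
  \psi_2=G_+(\lambda_+-\psi_1).
\]
Here $|G_\pm|$ is comparable to $\rho^{\mp1}$, and
\[
  |\nabla\log G_\pm|\lesssim\frac1\rho,\qquad |\lambda_\pm|\lesssim\frac1r,\qquad
  |\nabla\lambda_\pm|\lesssim\frac1{\rho r^2},\qquad
  |\lambda_+-\lambda_-|\lesssim\frac{\log\rho}{r^2}.
\]
It follows that
\begin{equation}\label{e:estimates}
  |\psi_1|\lesssim\frac1r,\qquad |\psi_2|\lesssim\frac1{(1+\rho)r},\qquad
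  |\nabla\psi|\lesssim\frac1{(1+\rho)r^2}.
\end{equation}

In the region where $\rho\le3\rho_0$ and $|x_3|$ is large, $M$ is smoothly close to $H$, so it has a collar of uniform width. On this part of $M$, the function $\lambda(z)-\lambda(x_3)$ and its gradient are $\lesssim r^{-2}$. Using the collar, extend it to a function $k$ on $W\cap\{\rho\le2\rho_0\}$ with the same bounds, and let $\psi=(\lambda(x_3)+k,\,0)^T$. This satisfies \eqref{e:bc} and \eqref{e:estimates}. Where $\rho_0\le\rho\le2\rho_0$, the two definitions of $\psi$ differ by $\lesssim r^{-2}$, so we can patch them and still have \eqref{e:estimates}.

Let $\eta_R$ be a fixed cutoff function of $r/R$, so that $|\nabla\eta_R|\lesssim1/((1+\rho)R)$. The integral of $(1+\rho)^{-2}$ over $\{r\le R\}$ is $\lesssim R^2$. Summing over dyadic ranges of $r$ gives (1), and the integral in (2) is $\lesssim R^{-2}$. Finally, near $p$ the diagonal entries of $\dbar\hat X$ are $\lesssim|dz|$ and the other entries are $\lesssim(1+\rho)|dz|$. Thus by \eqref{e:estimates},
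\[
  |\psi^\dagger(\dbar\hat X)\psi|\lesssim r^{-2}|dz| .
\]
On $M$, the form $d\eta_R$ is $\lesssim R^{-1}|dz|$ and is supported where $|z|$ is comparable to $R$. Hence the integral in (3) is $\lesssim1/R$.
\end{proof}

\section{The spinors of a Jacobi field}\label{section:jacobi}

Let $u$ be a Jacobi field and let $V=uN$. The corresponding variation of $N$ is $-\nabla u$, so the variations of the flux and torque forms are
\begin{equation}\label{e:variations}
  dV^*:=dV\times N-dX\times\nabla u,\qquad
  \tau:=V\times dX^*+X\times dV^* .
\end{equation}
For any immersion, the exterior derivatives of $dX\times N$ and of $X\times(dX\times N)$ are multiples of the mean curvature. Hence both forms in \eqref{e:variations} are closed. They represent $\delta F$ and $\delta T$. The map $V^*$ is defined locally, up to an additive constant, and we let
\[
  Z=V+iV^*,\qquad \Phi=(\Phi_1,\Phi_2)=s\hat Z .
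\]

\begin{lemma}\label{lemma:holomorphic}
The form $dZ\cdot X_\zeta$ vanishes, and $Z_{\bz}$ is a multiple of $X_\zeta$. The spinors $\Phi_1$ and $\Phi_2$ are holomorphic, and
\begin{equation}\label{e:Phi}
  u=\re\frac{\Phi s^\dagger}{|s|^2},\qquad
  \Phi_\zeta\,\eps\,s^T+s_\zeta\,\eps\,\Phi^T=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $X_\zeta\times N=-iX_\zeta$ and $X_{\bz}\times N=iX_{\bz}$. Thus $v+iv\times N$ is a multiple of $X_\zeta$ for every complex tangent vector $v$. Since $dX\times\nabla u$ is normal, the tangential part of $dZ$ is a multiple of $X_\zeta$. That vector is null, so $dZ\cdot X_\zeta=0$. The normal component of $Z_{\bz}$ is
\[
  u_{\bz}-i\,\nabla u\cdot(N\times X_{\bz})=u_{\bz}-\nabla u\cdot X_{\bz}=0 .
\]
Hence $Z_{\bz}$ is a multiple of $X_\zeta$, and so $\Phi_{\bz}=s\hat Z_{\bz}=0$.

By \eqref{e:pauli} and \eqref{e:weierstrass}, $Z\cdot N=\frac12\tr(\hat Z\hat N)=\Phi s^\dagger/|s|^2$, which gives the first equation in \eqref{e:Phi}. Likewise $Z_\zeta\cdot X_\zeta=0$ means that $s\hat Z_\zeta t=0$, that is, $\Phi_\zeta t=s_\zeta\hat Zt$. By \eqref{e:transpose}, this is the second equation.
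\end{proof}

\begin{proposition}\label{prop:ends}
If $u$ is decaying, then near each puncture there is a single-valued branch of $V^*$ for which $\Phi_j$ extends to a holomorphic section of $S_j$, for $j=1,2$. If $M$ has one end and $u$ is merely bounded, then $u-v\cdot N$ is decaying for some $v\in\RR^3$.
\end{proposition}

\begin{proof}
Suppose $M$ has several ends. In a coordinate $\zeta$ centered at a puncture, the Jacobi equation is $\Delta u+|\nabla N|^2u=0$, and $N$ is smooth at $0$. Thus $u$ extends smoothly, with $u(0)=0$. Since $dV\times N=u\,dN\times N$ and $|dX\times\nabla u|=|du|$, the form $dV^*$ is bounded in this coordinate. Hence it has no period around $0$, and one branch of $V^*$ is $\lesssim|\zeta|$. For that branch $|Z|\lesssim|\zeta|$. Therefore $\Phi$ is bounded, and its singularity is removable.

Now suppose that $M$ has one end and that $u$ is bounded. A loop around $p$ bounds in $M$, so every branch of $V^*$ near $p$ is single-valued. Choose one, and write
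\[
  \Phi_j=\lambda_js_j,\qquad m=\lambda_1+\lambda_2,\qquad n=\lambda_1-\lambda_2 .
\]
Since $s_1/s_2=e^{iz}$, the equations \eqref{e:Phi} become
\begin{equation}\label{e:mn}
  u=\tfrac12\re(m-n\vartheta),\qquad n'=-im,
\end{equation}
where $\vartheta=\tanh y$. Using $\vartheta_z=-\frac i2(1-\vartheta^2)$, we find that
\begin{align*}
  4u_z&=m'+im\vartheta+i(1-\vartheta^2)\re n,\\
  4u_{zz}&=m''+im'\vartheta+m(1-\vartheta^2)-\vartheta(1-\vartheta^2)\re n,
\end{align*}
and therefore
\[
  m''+m=4(u_{zz}-i\vartheta u_z).
\]
In the coordinate $z$, the Jacobi equation is $\Delta u+2(1-\vartheta^2)u=0$. By interior estimates, the first and second derivatives of $u$ are bounded near $p$, and so $m''+m$ is bounded. By Lemma~\ref{lemma:laurent} and \eqref{e:mn}, there are constants $c_0,\dots,c_3$ such that
\begin{align*}
  m&=c_0+c_1e^{iz}+c_2e^{-iz}+O(z^{-1}),\\
  n&=-ic_0z-c_1e^{iz}+c_2e^{-iz}+2c_3+O(z^{-1}).
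\end{align*}
(There is no logarithmic term because $n$ is single-valued.)

Let $v\in\CC^3$ be the vector with $\hat v=\left(\begin{smallmatrix}c_3&c_1\\c_2&-c_3\end{smallmatrix}\right)$. The terms involving $c_1$, $c_2$, and $c_3$ are exactly the functions $m$ and $n$ that correspond to $s\hat v$. Hence
\[
  u-(\re v)\cdot N-\tfrac12\re(c_0+ic_0z\vartheta)
\]
tends to $0$ at $p$. Since $u$ is bounded, $c_0=0$. Thus $u-(\re v)\cdot N$ is decaying, and $\Phi_j-(s\hat v)_j=O(z^{-1})s_j$.

If $u$ itself is decaying, then $\re v=0$, because $N$ has dense image on every neighborhood of $p$. In that case $V^*-\im v$ is the required branch.
\end{proof}

Suppose $u$ is decaying. Choose a smooth map $U:M\to\RR^3$ that agrees near each puncture with the branch of $V^*$ constructed above, and let
\begin{equation}\label{e:alpha}
  \alpha=dV^*-dU .
\end{equation}
This is a closed form with compact support. Its class in $H^1_c(M;\RR^3)$ is the lift of $\delta F$ that appears in Theorem~\ref{thm:first}.

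\section{An inequality for each side of the surface}\label{section:inequality}

\begin{definition}
An {\em admissible pair} $(\varphi,a)$ consists of a smooth section $\varphi$ of $S_1$ or of $S_2$ over $\Sigma$, together with a smooth, closed, compactly supported $\CC^2$-valued one-form $a$ on $M$, such that
\[
  \varphi_{\bz}+s\,a_{\bz}=0 .
\]
Here $a=a_\zeta\,d\zeta+a_{\bz}\,d\bz$. For such a pair, let
\[
  E(\varphi,a)=\int_M\Big(2\re\big(i\,a^\dagger\wedge t\varphi\big)-i\,a^\dagger\wedge\hat Xa\Big).
\]
\end{definition}

Note that $t\varphi$ is a $\CC^2$-valued form of type $(1,0)$, and that the integrand is real and has compact support. One should think of $\varphi+s\int a$ as a multivalued holomorphic spinor.

\begin{proposition}\label{prop:side}
Let $(\varphi,a)$ be an admissible pair. If $a$ is the restriction of a closed, compactly supported form on $W^\pm$, then
\[
  \pm E(\varphi,a)\ge0 .
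\]
If equality holds, then $\varphi$ vanishes near every puncture.
\end{proposition}

\begin{proof}
Write $W$ for $W^\pm$, and write $a$ also for the form on $W$. If $\omega=\sum\omega_k\,dx_k$ is a $\CC^2$-valued one-form, let $c(\omega)=\sum\sigma_k\omega_k$. Thus $D\psi=c(d\psi)$ is the Dirac operator. By \eqref{e:pauli},
\[
  \big(|\omega|^2-|c(\omega)|^2\big)\,dx_1\wedge dx_2\wedge dx_3
  =i\,\omega^\dagger\wedge d\hat X\wedge\omega .
\]
Let $\psi$ be the extension of $\varphi$ given by Lemma~\ref{lemma:extension}, and let $\omega=d\psi+a$. Then the right side is $d\Theta$, where
\[
  \Theta=i\,\psi^\dagger d\hat X\wedge d\psi
        +2\re\big(i\,\psi^\dagger d\hat X\wedge a\big)
        -i\,a^\dagger\wedge\hat Xa .
\]

We calculate the restriction of $\Theta$ to $M$. Let $\chi=t^\dagger\psi$, and let $\mu$ be the real form $i\,d\zeta\wedge d\bz$. By \eqref{e:weierstrass},
\[
  \psi^\dagger d\hat X=\bar\chi\,s\,d\zeta+\bar\varphi\,t^\dagger d\bz .
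\]
Since $s$ is holomorphic and $t^\dagger$ is antiholomorphic, we have $s\psi_{\bz}=\varphi_{\bz}$ and $t^\dagger\psi_\zeta=\chi_\zeta$. (This is where minimality is used.) Hence
\begin{align*}
  i\,\psi^\dagger d\hat X\wedge d\psi
   &=(\bar\chi\varphi_{\bz}-\bar\varphi\chi_\zeta)\,\mu
    =2\re(\bar\chi\varphi_{\bz})\,\mu-i\,d(\bar\varphi\chi\,d\bz),\\
  2\re\big(i\,\psi^\dagger d\hat X\wedge a\big)
   &=2\re(\bar\chi\,sa_{\bz}-\bar\varphi\,t^\dagger a_\zeta)\,\mu
    =2\re(\bar\chi\,sa_{\bz})\,\mu+2\re\big(i\,a^\dagger\wedge t\varphi\big).
\end{align*}
When we add these, the terms containing $\bar\chi$ cancel by admissibility. Thus on $M$,
\[
  \Theta=2\re\big(i\,a^\dagger\wedge t\varphi\big)-i\,a^\dagger\wedge\hat Xa
         -i\,d\big(\psi^\dagger(\dbar\hat X)\psi\big).
\]
By Stokes' theorem,
\[
  \int_W\eta_R\,d\Theta=\pm\int_M\eta_R\Theta-\int_Wd\eta_R\wedge\Theta .
\]
Now let $R\to\infty$. Since $a$ has compact support, the three conclusions of Lemma~\ref{lemma:extension} give
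\begin{equation}\label{e:reilly}
  \int_W|\omega|^2-\int_W|c(\omega)|^2=\pm E(\varphi,a).
\end{equation}

Let $\Dd$ be the space of smooth, compactly supported maps $\xi:W\to\CC^2$ with $s\xi=0$ on $M$. If $\xi\in\Dd$, the same calculation applies to $\psi+\xi$, so \eqref{e:reilly} remains true with $\omega+d\xi$ in place of $\omega$. It also applies to $\xi$ itself, with the pair $(0,0)$, and shows that
\begin{equation}\label{e:isometry}
  \int_W|d\xi|^2=\int_W|D\xi|^2 .
\end{equation}
By Theorem~\ref{thm:dense} in the appendix, there are $\xi_n\in\Dd$ with $D\xi_n\to-c(\omega)$ in $L^2$. By \eqref{e:isometry}, the forms $\omega+d\xi_n$ converge in $L^2$, and by \eqref{e:reilly},
\[
  \pm E(\varphi,a)=\lim_{n\to\infty}\int_W|\omega+d\xi_n|^2\ge0 .
\]

Suppose equality holds, and let $\psi_n=\psi+\xi_n$. Then $d\psi_n\to-a$ in $L^2$. Since $W$ is connected, the Poincar\'e inequality gives constants $b_n\in\CC^2$ such that $\psi_n-b_n$ converges in the Sobolev space $W^{1,2}$ on compact subsets of $W$. Taking traces, we see that $\varphi-sb_n$ converges locally in $L^2$ on $M$. Since $s_1$ and $s_2$ are linearly independent, the $b_n$ converge. Thus $\psi_n$ converges locally to a map $f$ with
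\[
  df=-a\ \text{ on $W$},\qquad sf=\varphi\ \text{ on $M$}.
\]
Outside a compact set, $f$ is locally constant. We must show that it is zero near each end of $M$.

If $M$ has one end, then $sf/s_j=\varphi/s_j$ tends to $0$ at $p$ for $j=1$ or $j=2$. Since $s_1/s_2=e^{iz}$, this forces the constant $f$ to be $0$.

Suppose $M$ has several ends. In the region between two consecutive ends, the constant $f$ is such that $sf$ has no pole at either of them. Since $s_1$ has a pole at one and $s_2$ at the other, $f=0$. The region above the top end contains a solid cone $C=\{x_3\ge\rho+\text{const}\}$ on which $\psi$ and $a$ vanish. By the Sobolev inequality on $C$,
\[
  \|\xi_n\|_{L^6(C)}\lesssim\|d\xi_n\|_{L^2(C)}\to0 ,
\]
so $f=0$ in that region as well. The region below the bottom end is treated in the same way.
\end{proof}

\begin{corollary}\label{cor:vanishing}
For $j=1,2$, we have $H^0(\Sigma,S_j)=H^1(\Sigma,S_j)=0$.
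\end{corollary}

\begin{proof}
If $\varphi$ is a holomorphic section of $S_j$, then $(\varphi,0)$ is admissible and $E(\varphi,0)=0$. Thus $\varphi$ vanishes near the punctures, and hence everywhere. The vanishing of $H^1$ follows from \eqref{e:degree} and the Riemann--Roch theorem.
\end{proof}

\section{The Main Theorems}\label{section:main}

Let $\alpha$ be any smooth, closed, compactly supported $\RR^3$-valued one-form on $M$. By Corollary~\ref{cor:vanishing}, there is a unique row $\varphi^\alpha=(\varphi^\alpha_1,\varphi^\alpha_2)$, with $\varphi^\alpha_j$ a smooth section of $S_j$, such that
\begin{equation}\label{e:cousin}
  \varphi^\alpha_{\bz}+i\,s\,\hat\alpha_{\bz}=0 .
\end{equation}
It depends linearly on $\alpha$. For two such forms $\alpha$ and $\beta$, let
\[
  B(\alpha,\beta)=2\int_M\Big(\re\tr\big(\hat\beta\wedge t\varphi^\alpha\big)
                  +\beta\dwedge(X\times\alpha)\Big).
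\]

\begin{lemma}\label{lemma:B}
The form $B$ is symmetric. If $\alpha$ is the restriction of a closed, compactly supported form on $W^\pm$, then $\pm B(\alpha,\alpha)\ge0$, with equality only if $\varphi^\alpha$ vanishes near the punctures.
\end{lemma}

\begin{proof}
The two-form $\beta\dwedge(X\times\alpha)$ is symmetric in $\alpha$ and $\beta$, since both the wedge product and the triple product are alternating. By \eqref{e:transpose} and \eqref{e:cousin},
\[
  \tr\big(\hat\beta\wedge t\varphi^\alpha\big)
  =\varphi^\alpha\hat\beta_{\bz}\,t\ d\bz\wedge d\zeta
  =-i\,\varphi^\alpha\eps\,(\varphi^\beta_{\bz})^T\,d\bz\wedge d\zeta .
\]
Since $\eps$ is antisymmetric, it follows that
\[
  \tr\big(\hat\beta\wedge t\varphi^\alpha\big)-\tr\big(\hat\alpha\wedge t\varphi^\beta\big)
  =-i\,d\big(\varphi^\alpha_1\varphi^\beta_2-\varphi^\alpha_2\varphi^\beta_1\big).
\]
Because $S_1\otimes S_2$ is the canonical bundle, the expression in parentheses is a smooth one-form on all of $\Sigma$. Thus $B$ is symmetric by Stokes' theorem.

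Let $a_j$ be the $j$th column of $i\hat\alpha$. Then $(\varphi^\alpha_j,a_j)$ is admissible. Since $\hat\alpha$ is Hermitian,
\[
  \sum_ji\,a_j^\dagger\wedge t\varphi^\alpha_j=\tr\big(\hat\alpha\wedge t\varphi^\alpha\big),
\]
and, by \eqref{e:pauli},
\[
  -\sum_ji\,a_j^\dagger\wedge\hat Xa_j=-i\tr\big(\hat\alpha\wedge\hat X\hat\alpha\big)
  =2\,\alpha\dwedge(X\times\alpha).
\]
Hence $B(\alpha,\alpha)=E(\varphi^\alpha_1,a_1)+E(\varphi^\alpha_2,a_2)$, and the second assertion follows from Proposition~\ref{prop:side}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
Let $U$ and $\alpha$ be as in \eqref{e:alpha}, and let $Y=V+iU$. Then $dZ=dY+i\alpha$, so Lemma~\ref{lemma:holomorphic} shows that $s\hat Y$ satisfies \eqref{e:cousin}. By Proposition~\ref{prop:ends}, its entries are smooth sections of $S_1$ and $S_2$ over $\Sigma$. Therefore
\[
  \varphi^\alpha=s\hat Y,\qquad t\varphi^\alpha=(\partial\hat X)\hat Y .
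\]
Let $\beta$ be closed and compactly supported. By \eqref{e:pauli} and the formula $2\,\partial X=dX+i\,dX^*$,
\[
  \re\tr\big(\hat\beta\wedge t\varphi^\alpha\big)
  =-2\,\beta\dwedge\im(\partial X\times Y)
  =\beta\dwedge(V\times dX^*+U\times dX).
\]
On the other hand, by \eqref{e:variations} and \eqref{e:alpha},
\[
  \tau=V\times dX^*+U\times dX+X\times\alpha+d(X\times U).
\]
The exact term has zero integral against $\beta$, so
\begin{equation}\label{e:torque}
  B(\alpha,\beta)=2\int_M\beta\dwedge\tau .
\end{equation}

Now write $\alpha=\alpha_++\alpha_-$, where $\alpha_\pm$ is the restriction of a closed, compactly supported form on $W^\pm$. (The Mayer--Vietoris sequence gives this up to the differential of a compactly supported function. That function can be extended to $W^+$ and its differential absorbed into $\alpha_+$.) By \eqref{e:torque} and Lemma~\ref{lemma:B},
\[
  2\ell(\delta F,\delta T)=B(\alpha_++\alpha_-,\ \alpha_+-\alpha_-)
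  =B(\alpha_+,\alpha_+)-B(\alpha_-,\alpha_-)\ge0 .
\]
If equality holds, then $\varphi^{\alpha_+}$ and $\varphi^{\alpha_-}$ vanish near the punctures, and hence so does their sum $\varphi^\alpha$. But $\varphi^\alpha=\Phi$ there. By \eqref{e:Phi}, $u$ then vanishes on an open set, and by analyticity it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
The assertion about bounded Jacobi fields is part of Proposition~\ref{prop:ends}. By Theorem~\ref{thm:first}, a decaying Jacobi field with $\delta T=0$ is zero. If $M$ has one end, the same is true of a decaying Jacobi field with $\delta F=0$.

Suppose that $M$ has several ends and that $u$ is square-integrable. By interior estimates $u$ is decaying, so it extends smoothly to $\Sigma$. Near a puncture the area element is comparable to $|\zeta|^{-4}|d\zeta|^2$, so $|u|\lesssim|\zeta|^2$. It follows that $|Z|\lesssim|\zeta|^2$ and $|dZ|\lesssim|\zeta||d\zeta|$. Thus $\tau$ is bounded in the coordinate $\zeta$ and has no periods around the punctures. In other words, $\delta T$ comes from a class on $\Sigma$.

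Let $L_\pm$ be the image of $H^1_c(W^\pm)$ in $H^1(\Sigma)$. Together these two subspaces span $H^1(\Sigma)$. By Stokes' theorem on $W^\pm$, each is isotropic for the cup product, and so has dimension at most $g$. Hence $H^1(\Sigma)=L_+\oplus L_-$. Now if $\delta F$ vanishes on closed curves, then $\alpha$ is exact on $\Sigma$, and therefore so are $\alpha_+$ and $\alpha_-$. Thus $\ell(\delta F,\delta T)=0$, and so $u=0$.

It remains to prove the dimension bounds. Let $\mathcal J$ be the space of decaying Jacobi fields if $M$ has one end, and the space of square-integrable Jacobi fields otherwise. We have shown that $u\mapsto[\alpha]$ embeds $\mathcal J$ in $H^1(\Sigma;\RR^3)$, a symplectic vector space of dimension $6g$. Thus it suffices to prove that the image is isotropic.

Let $u,\tilde u\in\mathcal J$, and use tildes for the objects associated with $\tilde u$. By Lemma~\ref{lemma:holomorphic},
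\[
  Z_\zeta\cdot\tilde Z_{\bz}=Z_{\bz}\cdot\tilde Z_\zeta=0 ,
\]
so $dZ\dwedge d\tilde Z=0$. Substitute $dZ=dY+i\alpha$ and $d\tilde Z=d\tilde Y+i\tilde\alpha$, and integrate over the surface $M'$ obtained by removing small disks around the punctures. This gives
\begin{equation}\label{e:isotropy}
  \int_M\alpha\dwedge\tilde\alpha=\int_{\partial M'}Z\cdot d\tilde Z .
\end{equation}
If $M$ has several ends, the right side tends to $0$ as the disks shrink.

If $M$ has one end, write $\Phi_j=\lambda_js_j$, where $\lambda_j=O(z^{-1})$, and define a holomorphic map $Z_0$ near $p$ by
\[
  \hat Z_0=\begin{pmatrix}0&\lambda_2/G\\ G\lambda_1&0\end{pmatrix}.
\]
Then $s\hat Z_0=s\hat Z$, so $Z=Z_0+kX_z$ for some function $k$. Define $\tilde Z_0$ and $\tilde k$ in the same way. By Lemma~\ref{lemma:holomorphic} and the fact that $X_z$ is null, both $d\tilde Z$ and $dZ_0$ have zero dot product with $X_z$. Hence
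\[
  Z\cdot d\tilde Z=Z_0\cdot d\tilde Z=Z_0\cdot d\tilde Z_0+d\big(\tilde k\,Z_0\cdot X_z\big).
\]
Finally,
\[
  2\,Z_0\cdot d\tilde Z_0
  =\big(\lambda_2(\tilde\lambda_1'+i\tilde\lambda_1)+\lambda_1(\tilde\lambda_2'-i\tilde\lambda_2)\big)\,dz
  =O(z^{-2})\,dz ,
\]
which has no residue at $p$. Thus \eqref{e:isotropy} vanishes in this case too.
\end{proof}

\section{A local uniqueness theorem}\label{section:local}

Fix $g\ge1$. Let $\Tt$ be the space of triples $(\Sigma,p,[z])$, where $(\Sigma,p)$ is a marked, pointed Riemann surface of genus $g$, and $[z]$ is the germ of a function with a simple pole at $p$, taken modulo functions that vanish at $p$. It is a bundle over the Teichm\"uller space of pointed surfaces with fibers of complex dimension two, so it is a complex manifold of dimension $3g$.

A marked, normalized genus-$g$ helicoid determines a point of $\Tt$ by \eqref{e:end}. It also determines a spin structure on $\Sigma$, namely the extension of $S$ with frame $z^{-1}e^{-iz/2}s_1$ at $p$. Two points of $\Mm_g$ are close if they have the same spin structure and their points in $\Tt$ are close. As the first step of the following proof shows, this is the same as requiring that their Weierstrass data be close.

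\begin{proof}[Proof of Theorem~\ref{thm:third}]
Let $w_0\in\Tt$ be the point determined by $M$. For $w$ near $w_0$, choose a representative $z^0_w$ of $[z]$ that depends holomorphically on $w$, and let $S_w$ be the continuation of the spin bundle of $M$. Let $S_{1,w}$ and $S_{2,w}$ be the line bundles that equal $S_w$ away from $p$ and have the frames
\[
  (z^0_w)^{-1}e^{\pm iz^0_w/2}\sqrt{dz^0_w}
\]
at $p$. By Corollary~\ref{cor:vanishing} and semicontinuity, their cohomology vanishes for all $w$ near $w_0$. Hence each has a unique meromorphic section whose only pole is a simple pole at $p$ with prescribed leading coefficient, and that section depends holomorphically on $w$. Thus there are unique holomorphic sections of $S_w$ over $\Sigma_w\setminus\{p\}$ of the form
\[
  s_1=\big(1+O(z^{-1})\big)e^{iz^0_w/2}\sqrt{dz^0_w/2},\qquad
  s_2=\big(1+O(z^{-1})\big)e^{-iz^0_w/2}\sqrt{dz^0_w/2}.
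\]
They have no common zeros if $w$ is close to $w_0$.

Near $p$ we have $G=s_1/s_2=e^{iz_w}$ for a unique representative $z_w$ of $[z]$. The form $dh=2s_1s_2$ has no residue, so it has a primitive $h=z_w+O(z^{-1})$ there. As in Section~\ref{s:ends}, the equation $d\hat\Zz_w=2ts$ therefore has a unique multivalued solution with a branch of the form \eqref{e:normalized}. Let $\Nn$ be the set of $w$ for which $X_w=\re\Zz_w$ is single-valued. By uniqueness of the spinors, every point of $\Mm_g$ near $M$ is $X_w$ for some $w\in\Nn$ near $w_0$.

Identify $\Sigma_w$ with $\Sigma$ by diffeomorphisms that depend smoothly on $w$ and that take $z_w$ to $z$ near $p$. Choose loops based near $p$ that form a basis of $H_1(M)$. Let $P(w)$, $F(w)$, and $T(w)$ be the integrals along those loops of
\[
  d\re\Zz_w,\qquad d\im\Zz_w,\qquad\text{and}\qquad \re\Zz_w\times d\im\Zz_w ,
\]
starting with the branch \eqref{e:normalized}. These are smooth functions of $w$. The set $\Nn$ is the zero set of $P$, and on $\Nn$ the functions $F$ and $T$ are the flux and the torque.

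Suppose the theorem is false. Then there are points $w_n\ne w_n'$ in $\Nn$ converging to $w_0$ such that
\[
  \ell\big(F(w_n)-F(w_n'),\ T(w_n)-T(w_n')\big)\le0 .
\]
In a coordinate chart, we may assume that $(w_n-w_n')/|w_n-w_n'|$ converges to a unit vector $\dot w$. Let a dot denote the derivative at $w_0$ in the direction $\dot w$. Then
\begin{equation}\label{e:limit}
  \dot P=0,\qquad \ell(\dot F,\dot T)\le0 .
\end{equation}

Since $\dot P=0$, the variation $\dot X$ is single-valued. Write it as $uN+dX(e)$, where $e$ is a vector field on $M$. The maps $X_w$ are minimal immersions, so $u$ is a Jacobi field. The tangential part changes the flux and torque forms by their Lie derivatives along $e$, which are exact. Hence $\dot F=\delta F$ and $\dot T=\delta T$.

Near $p$, the Gauss map $G=e^{iz}$ does not depend on $w$. Thus by \eqref{e:weierstrass} and \eqref{e:normalized},
\[
  u=\re(\dot\Zz\cdot N)
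   =\re\frac{|G|^2(\dot h-\dot f_1)+(\dot f_2-\dot h)}{|G|^2+1}.
\]
Since $\dot h$, $\dot f_1$, and $\dot f_2$ all vanish at $p$, the field $u$ is decaying. By \eqref{e:limit} and Theorem~\ref{thm:first}, $u=0$.

Therefore $\dot X=dX(e)$, and so $\dot N=dN(e)$. Near $p$ we have $\dot N=0$ and $dN$ is invertible, so $e$ vanishes there. The variation of the conformal structure is thus its Lie derivative along a vector field that vanishes near $p$, and the coordinate $z$ does not vary at all. This means that the first-order deformation of $(\Sigma,p,[z])$ is trivial. That is, $\dot w=0$, a contradiction.
\end{proof}

\appendix
\section{Approximate solutions of the Dirac equation}

This appendix supplies the density statement used in Proposition~\ref{prop:side}. By \eqref{e:weierstrass}, the boundary condition $s\xi=0$ is equivalent to $\hat N\xi=-\xi$. It is known as the MIT bag condition.

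We need the following instance of boundary regularity for first-order elliptic systems. Let $\Omega\subset\RR^3$ be a compact region with smooth boundary, and let $N$ be a unit normal field along $\partial\Omega$. Suppose that $\theta\in L^2(\Omega;\CC^2)$ and that
\[
  \Big|\int_\Omega\theta^\dagger D\xi\Big|\lesssim\|\xi\|_{L^2(\Omega)}
\]
for all smooth $\xi$ with $\hat N\xi=-\xi$ on $\partial\Omega$. Then $\theta$ belongs to the Sobolev space $W^{1,2}(\Omega)$. This holds because the boundary condition and its adjoint are elliptic: for a nonzero tangent vector $v$, the matrix $\hat N\hat v$ interchanges the two eigenlines of $\hat N$. See \cite[Section~7]{BaBa12}, and also \cite{HM14}.

\begin{theorem}\label{thm:dense}
Let $W$ be $W^+$ or $W^-$, and let $\Dd$ be the space of smooth, compactly supported maps $\xi:W\to\CC^2$ with $\hat N\xi=-\xi$ on $M$. Then $\{D\xi:\xi\in\Dd\}$ is dense in $L^2(W;\CC^2)$.
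\end{theorem}

\begin{proof}
Suppose $\theta\in L^2$ is orthogonal to $D\xi$ for every $\xi\in\Dd$. Then $\theta$ is smooth and $D\theta=0$ in the interior of $W$. Let $\eta$ be a smooth function supported near a point of $M$, and let $\Omega\subset W$ be a smooth compact region that coincides with $W$ near the support of $\eta$. If $\xi$ satisfies the boundary condition on $\partial\Omega$, then $\eta\xi\in\Dd$, so
\[
  \int_\Omega(\eta\theta)^\dagger D\xi=-\int_\Omega\theta^\dagger\,\widehat{\nabla\eta}\,\xi .
\]
By the regularity theorem above, $\eta\theta\in W^{1,2}(\Omega)$. Hence we may integrate by parts, and we find that $\int_M\theta^\dagger\hat N\xi=0$ for all $\xi\in\Dd$. That is, $\hat N\theta=\theta$ on $M$.

Consider the vector field $J$ with components $J_k=\theta^\dagger\sigma_k\theta$. It is divergence-free, its length is $|\theta|^2$, and $J\cdot N=|\theta|^2$ on $M$. If $\eta_R$ is a fixed cutoff function of $|X|/R$, the divergence theorem gives
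\[
  \int_M\eta_R|\theta|^2\le\int_W|\nabla\eta_R|\,|\theta|^2 ,
\]
and the right side tends to $0$ as $R\to\infty$. Thus $\theta=0$ on $M$. Extended by zero, $\theta$ is then a weak solution of $D\theta=0$ on all of $\RR^3$. Since $D^2=\Delta$, it is harmonic and square-integrable, and so it is zero.
\end{proof}

\end{document}
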